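\documentclass[12pt]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\G}{\mathfrak{G}}
\newcommand{\St}{\mathfrak{St}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sset}{\subseteq}
\newcommand{\gend}[1]{\langle#1\rangle}
\newcommand{\smat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
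\numberwithin{equation}{section}

\begin{document}

\title[Rank two Kac--Moody groups and a reciprocity law]
{Rank two Kac--Moody groups over rings and a reciprocity law for $\SL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 20G44; Secondary: 19B14, 19C99, 20H05}

\begin{abstract}
Tits defined Kac--Moody groups over commutative rings by generators and
relations. In rank two we compare them with the matrix groups they are
meant to describe. For the affine diagram and the ring $k[s^{\pm1}]$
this is a problem left open by Bachmuth and Mochizuki in 1982: do the
elementary matrices generate $\SL_2(k[s^{\pm1},t^{\pm1}])$? We solve it
for every field $k$. They do if and only if $k$ has a prime number of
elements. The obstruction is a surjective character with values in
$k/\Z$, which comes from a reciprocity law for Toeplitz determinants.

Over $\Z$, we show that Tits' group of type $\tilde A_1$ does not embed in
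the corresponding group over $\Q$. We also show that in every hyperbolic
type of rank two, the stabilizer of the lattice in a regular highest
weight module is not finitely generated. This disproves the integrality
conjecture for Kac--Moody groups.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec-intro}

\noindent
This paper is about whether the generators and relations of a Steinberg
group describe the matrix group that one has in mind. We treat Dynkin
diagrams with two nodes and infinite Weyl group. Our results
\begin{enumerate}
\item
decide, for every field $k$, whether $\SL_2(k[s^{\pm1},t^{\pm1}])$ is
generated by elementary matrices (theorem~\ref{thm-main});
\item
give a new character of this group, which detects explicit
non-elementary matrices (theorem~\ref{thm-character});
\item
answer Tits' injectivity question negatively over $\Z$
(theorem~\ref{thm-not-injective}); and
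\item
disprove the integrality conjecture for Kac--Moody groups
(theorem~\ref{thm-hyperbolic}).
\end{enumerate}

To a generalized Cartan matrix $A$ and a commutative ring $D$, Tits
\cite{Tits} attached a Steinberg group $\St_A(D)$ and a quotient
$\G_A(D)$, the simply connected Kac--Moody group. Allcock \cite{Allcock}
proved that $\St_A(D)$ is the amalgam of its pieces of rank at most two if
$A$ is $2$-spherical and $D$ satisfies a mild condition. He deduced that
many of the groups $\G_A(D)$ are finitely presented. To apply such results
to a concrete group, one must know that Tits' generators generate it and
that his relations suffice. The diagrams we study are the minimal ones
which are not $2$-spherical. For them, both properties can fail.

In type $\tilde A_1$ the concrete group is $\SL_2(D[t^{\pm1}])$. The image
of $\G_A(D)$ in it is the subgroup $\E_2(D[t^{\pm1}])$ generated by the
elementary matrices. Chu \cite{Chu} showed that this subgroup is proper if
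$D$ is a domain which is not B\'ezout. Our main theorem concerns the
principal ideal domains $D=k[s^{\pm1}]$.

\begin{theorem}[Elementary generation]
\label{thm-main}
Suppose $k$ is a field and $R=k[s^{\pm1},t^{\pm1}]$. Then
$\SL_2(R)=\E_2(R)$ if and only if $k=\F_p$ for some prime~$p$.
\end{theorem}

Suslin \cite{Suslin} proved that $\SL_n=\E_n$ for $n\geq3$ over every ring
of polynomials or Laurent polynomials over a field. For $n=2$, Cohn
\cite{Cohn} found a counterexample over $k[s,t]$, and Wright's work
\cite{Wright} gives one over $k[s^{\pm1},t]$. Bachmuth and Mochizuki
\cite{BM} proved $\SL_2\neq\E_2$ over $D[s^{\pm1},t^{\pm1}]$ for any domain
$D$ that is not a field, and singled out the case of a field as open.
Recently Ionin and Semidetnov \cite{IS}, building on Abramenko
\cite{Abramenko}, proved $\SL_2\neq\E_2$ when $k$ has a nontrivial discrete
valuation. They list $\F_p$, $\overline\F_p$, $\overline\Q$ and $\C$ among
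the remaining cases. Theorem~\ref{thm-main}, together with
\cite{BM,Cohn,Wright}, completes the classification.

\begin{corollary}[Polynomial and Laurent polynomial rings]
Suppose $k$ is a field and
$R=k[x_1^{\pm1},\dots,x_a^{\pm1},y_1,\dots,y_b]$. Then $\SL_2(R)=\E_2(R)$
if and only if either $a+b\leq1$, or else $(a,b)=(2,0)$ and $k=\F_p$ for
some prime~$p$.
\qed
\end{corollary}

The negative half of theorem~\ref{thm-main} comes from a homomorphism. For
$\lambda\in k$ consider the matrix of Cohn's type
\begin{equation}
\label{eq-Cohn}
C_\lambda=
\begin{pmatrix}
1-\lambda(s-1)(t-1)&\lambda(s-1)^2\\
-\lambda(t-1)^2&1+\lambda(s-1)(t-1)
\end{pmatrix}.
\end{equation}

\begin{theorem}[The reciprocity character]
\label{thm-character}
For every field $k$ there is a homomorphism
$$
\psi:\SL_2\bigl(k[s^{\pm1},t^{\pm1}]\bigr)\to k/\Z
$$
which vanishes on the elementary matrices and sends $C_\lambda$ to
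$\lambda$, for all $\lambda\in k$.
\end{theorem}

\noindent
(Notation: $k/\Z$ is the additive group of $k$ modulo the subgroup
generated by~$1$. It is trivial just if $k=\F_p$.)

\medskip
In particular, $\SL_2(\C[s^{\pm1},t^{\pm1}])$ is not perfect. The character
measures the failure of a local-global principle. Every matrix becomes
elementary after localizing at any prime of $k[s^{\pm1}]$. Comparing the
local factorizations yields a residue at each prime, and $\psi$ is the sum
of these residues. This resembles the way power reciprocity gives rise to
the characters of congruence subgroups studied by Bass, Milnor and Serre
\cite{BMS}. But $\psi$ is special to $\SL_2$: by Suslin's theorem
$\SL_3(R)$ is perfect.

Next we take $D=\Z$. The question whether $\G_A(D)$ embeds in the group
over the fraction field of a domain $D$ goes back to Tits. See
\cite{Allcock-affine}, and \cite{MM} for its history. Marquis and
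M\"uhlherr \cite{MM} proved injectivity for valuation rings and
$2$-spherical $A$, under a mild condition on the residue field. As they
recall, in finite type injectivity can fail over $\Z[1/p]$ but always holds
over $\Z$. The last statement does not extend to affine type.

\begin{theorem}[Tits' relations do not suffice]
\label{thm-not-injective}
If $A$ has type $\tilde A_1$, then the kernel of $\G_A(\Z)\to\G_A(\Q)$
contains an element of infinite order.
\end{theorem}

In indefinite type there is no loop group, and its place is taken by a
lattice stabilizer. Let $M$ be the irreducible module over $\Q$ with a
regular dominant highest weight. Let $M_\Z$ be the lattice generated from a
highest weight vector by the divided powers of the Chevalley generators.
Ali, Carbone, Liu and Murray \cite{ACLM} asked whether the stabilizer of
$M_\Z$ is generated by the integral points of the root groups. They
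conjectured a statement about the positive unipotent subgroup which implies
that it is. The integral root groups generate a finitely generated group,
so the next theorem refutes this conjecture.

\begin{theorem}[Tits' generators do not suffice]
\label{thm-hyperbolic}
Suppose $A$ has rank~$2$ and $A_{12}A_{21}>4$. Then the stabilizer of
$M_\Z$ in $\G_A(\Q)$ is not finitely generated, and neither is its image in
$\GL(M)$.
\end{theorem}

We do not know whether $\ker\psi=\E_2(R)$ for any field other than $\F_p$.
Also, theorems \ref{thm-not-injective} and~\ref{thm-hyperbolic} say nothing
about $2$-spherical diagrams such as $E_{10}$.

All four theorems come from the geometry of a product of two trees, the
space that Bux and Wortman \cite{BW} used for $\SL_2(\Z[t^{\pm1}])$. We
label its vertices by determinants. These are algebraic versions of the
$\tau$-functions of Segal and Wilson \cite{SW}, and they satisfy a form of
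the determinantal identity of Fomin and Zelevinsky \cite{FZ}. Our use of
them as a height follows the Morse theory of Bestvina and Brady \cite{BB}
and the reduction of modular symbols by Ash and Rudolph \cite{AR}.

\medskip
Here is the plan. Section~\ref{sec-examples} describes the affine group and
gives examples. Section~\ref{sec-frames} introduces frames and their
heights. Section~\ref{sec-descent} proves a criterion for elementary
generation, which section~\ref{sec-positive} verifies for discrete
valuation rings and for $\F_p[s^{\pm1}]$. The reciprocity law is in
section~\ref{sec-reciprocity}, and section~\ref{sec-character} deduces
theorems \ref{thm-character} and~\ref{thm-main}. Sections
\ref{sec-not-injective} and~\ref{sec-hyperbolic} prove the two theorems
over $\Z$. They do not depend on the results of sections
\ref{sec-frames}--\ref{sec-character}.

\section{Examples}
\label{sec-examples}

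\noindent
We write $e_{12}(f)$ and $e_{21}(f)$ for the upper and lower elementary
matrices with off-diagonal entry~$f$.

\begin{example}[Tits' group of type $\tilde A_1$]
\label{ex-Tits}
Suppose $D$ is a domain and $R=D[t^{\pm1}]$. The real root groups
correspond to the groups $e_{12}(Dt^j)$ and $e_{21}(Dt^j)$ with $j\in\Z$.
Two roots form a prenilpotent pair just if both are upper or both are
lower. For $u\in R^*$, we call
$$
n(u)=e_{12}(u)\,e_{21}(-u^{-1})\,e_{12}(u),
$$
and the same word with $1$ and $2$ exchanged, \emph{Weyl words}. The
defining relations of $\G_A(D)$ are of three kinds
\cite[\S\S6, 12]{Allcock}:
\begin{enumerate}
\item each root group is a copy of $D$, the upper ones commute with each
other, and so do the lower ones;
\item a Weyl word conjugates each element of a root group to a specified
element of a root group;
\item certain products of Weyl words are trivial.
\end{enumerate}
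They all hold in $\SL_2(R)$, so there is a surjection $\G_A(D)\to\E_2(R)$.
If $D$ is a field, then its kernel lies in the standard torus
\cite[\S7.6]{Marquis}.
\end{example}

\begin{example}[Cohn matrices]
\label{ex-Cohn}
Put $m=s-1$ and $c=(m,t-1)$. Then $C_\lambda$ is the transvection
$z\mapsto z+\lambda\det(c,z)\,c$, so $C_\lambda C_\mu=C_{\lambda+\mu}$. The
second column of $C_1$ is $(m^2,1-m+mt)$. We have
$$
s(1-m+mt)\equiv1+mt\pmod{m^2},
\qquad
t^2m^2\equiv1\pmod{1+mt}.
$$
So row operations reduce this column to $(0,1)$, and $C_1$ is elementary.
By theorem~\ref{thm-character}, $C_\lambda$ is elementary if and only if
$\lambda$ lies in the image of $\Z$. The non-elementary matrix of \cite{IS}
is the case where $1/\lambda$ is a uniformizer of a discrete valuation.
\end{example}

\begin{example}[Finite fields]
If $k=\F_q$ has characteristic $p$, then $\ker\psi$ has index $q/p$. It
contains $\E_2(R)$, so it maps onto $\SL_2$ of every finite quotient ring of
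$R$. For $q>p$ it is therefore not a congruence subgroup.
\end{example}

\section{Frames and heights}
\label{sec-frames}

\noindent
In this section $D$ is a principal ideal domain with fraction field $K$. We
identify fractional ideals with elements of $K^*/D^*$, and put
$$
R=D[t^{\pm1}],\qquad\Lambda=R^2,\qquad\V=K[t^{\pm1}]^2.
$$

Let $T_+$ and $T_-$ be the Bruhat--Tits trees for the valuations of $K(t)$
at $t=0$ and $t=\infty$ \cite[II.1]{Serre}. Their vertices are the
subspaces $gK[t]^2$, resp.\ $gt^{-1}K[t^{-1}]^2$, of $\V$, taken up to
multiplication by powers of $t$. Here $g$ varies over
$\GL_2(K[t^{\pm1}])$. The \emph{type} of a vertex is the parity of the
degree of the monomial $\det g$.

Let $G_0(D)=\SL_2(D)$ and let $G_1(D)$ be its conjugate by $\diag(1,t)$. In
either tree, these groups fix the two ends of an edge, and act transitively
on the edges at their respective ends. So together they act transitively on
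the edges of each tree. In particular, every vertex is given by some
$g\in\GL_2(R)$. If $D$ is Euclidean then
\begin{equation}
\label{eq-generators}
\E_2(R)=\gend{G_0(D),G_1(D)},
\end{equation}
since the right side contains $e_{12}(D)$, $e_{12}(Dt^{-1})$, $n(1)$ and
$\diag(t,t^{-1})$.

A \emph{frame} is a subspace $V=gK^2$ of $\V$, with
$g\in\GL_2(K[t^{\pm1}])$. It gives a grading $\V=\bigoplus_i t^iV$, and we
write $V_{\geq0}$, $V_{<0}$ and so on for the sums of graded pieces. We
regard $V$ as the vertex $(V_{\geq0},V_{<0})$ of $T_+\times T_-$. The frames
$t^jV$ give the same vertex, and we distinguish them only in calculations.
On $V$ the determinant takes values in $t^jK$ for some $j$, and we write
$\omega$ for the form $t^{-j}\det$. A lattice in $V$ is \emph{unimodular}
if $\omega$ takes a unit value on a basis. We define
\begin{gather*}
L^+(V)=V\cap(\Lambda+V_{>0}),\qquad L^-(V)=V\cap(\Lambda+V_{<0}),\\
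h(V)=\hbox{the order ideal of }
\Lambda\big/\bigl((\Lambda\cap V_{\geq0})\oplus(\Lambda\cap V_{<0})\bigr).
\end{gather*}
The last module is finitely generated and torsion over $D$, and its order
ideal means the product of its elementary divisors. We call $h(V)$ the
\emph{height} of $V$. Clearly $h(tV)=h(V)$, and heights are compatible with
localizing $D$. The substitution $t\mapsto t^{-1}$ preserves heights and
exchanges $L^+$ with~$L^-$.

For a line $X\sset V$ we write $x^\pm$ for a generator of $L^\pm(V)\cap X$,
and similarly with other letters. If $V=X\oplus Y$ then $V'=tX\oplus Y$ is a
frame, which we say is got from $V$ by a \emph{move}. We have
\begin{equation}
\label{eq-move}
V'_{\geq0}=Y\oplus V_{>0},\qquad V'_{<0}=X\oplus V_{<0}.
\end{equation}
So $V$ and $V'$ are opposite corners of a square in $T_+\times T_-$.

\begin{lemma}[Moves]
\label{lem-moves}
With this notation,
\begin{enumerate}
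\item\label{it-unimodular}
$L^+(V)$ and $L^-(V)$ are unimodular lattices;
\item\label{it-transition}
$L^+(V')\cap tX=t\pr_XL^+(V)$ and $L^-(V')\cap Y=\pr_YL^-(V)$;
\item\label{it-height}
$h(V')=h(V)\,\omega(x^-,y^+)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $V_{\geq0}=gK[t]^2$ with $g\in\GL_2(R)$. Then
$\Lambda\cap V_{\geq0}=gD[t]^2$. So the $V$-components of the columns of $g$
form a basis of $L^+(V)$, and their determinant is $\det g$. This and
symmetry prove \eqref{it-unimodular}. Part \eqref{it-transition} is
immediate from \eqref{eq-move}.

For \eqref{it-height}, let $N$ be the quotient of $\Lambda$ by
$(\Lambda\cap V'_{\geq0})\oplus(\Lambda\cap V_{<0})$. It is finitely
generated, and $N\otimes K=X$. The images of $\Lambda\cap V_{\geq0}$ and
$\Lambda\cap V'_{<0}$ in $N$ map isomorphically to the lattices
$\pr_XL^+(V)$ and $Dx^-$ in $X$. The quotients of $N$ by these images have
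order ideals $h(V)$ and $h(V')$. Therefore
\begin{equation}
\label{eq-index}
Dx^-=\frac{h(V')}{h(V)}\,\pr_XL^+(V).
\end{equation}
By \eqref{it-unimodular}, $\omega(\,\cdot\,,y^+)$ maps $\pr_XL^+(V)$
onto~$D$.
\end{proof}

We call $X$ \emph{balanced} in $V$ if $Dx^+=Dx^-$, and we call $V$
\emph{flat} if $L^+(V)=L^-(V)$. By unimodularity, if both members of a
basis of $L^+(V)$ span balanced lines then $V$ is flat.

\begin{lemma}[Moves that preserve the height]
\label{lem-level}
Suppose $x,y$ is a basis of $L^+(V)$ and $X=Kx$ is balanced. Put $Y=Ky$ and
$V_i=t^iX\oplus Y$. Suppose $l\geq1$, and that $V_i$ is flat for $0<i<l$.
Then $h(V_l)=h(V)$, the vector $t^lx$ is primitive in $L^+(V_l)$, and $y$ is
primitive in $L^-(V_l)$. If $Y$ is balanced in $V_l$, then $t^lx,y$ is a
basis of $L^+(V_l)$.
\end{lemma}

\begin{proof}
We have $\pr_XL^+(V)=Dx$. Also $\pr_YL^-(V)=Dy$, because $x$ is primitive
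in the unimodular lattice $L^-(V)$. So lemma~\ref{lem-moves} gives the case
$l=1$. If $V_1$ is flat, then we repeat the argument with the basis $tx,y$.
\end{proof}

The \emph{cusp} of a line $X\sset V$ is its $K[t^{\pm1}]$-span. We also call
it a cusp of $V$. To describe all frames with a given cusp, choose a basis
$v,w$ of $\V$ over $K[t^{\pm1}]$ such that $v\in\Lambda$ generates the cusp.
Up to powers of $t$, these frames are
$$
V(i,f)=Kt^iv\oplus K(w+fv),
\qquad i\in\Z,\quad f=\textstyle\sum f_jt^j\in K[t^{\pm1}].
$$
The frame $V(i,f)$ does not depend on $f_i$, which just selects a complement
to $Kt^iv$. Write $h(i,f)$ for its height, and define integral ideals
$c^\pm(i,f)$ by $L^\pm\cap Kt^iv=c^\pm(i,f)^{-1}t^iv$. By the definition of
$L^\pm$, the ideal $c^+(i,f)$ involves only the $f_j$ with $j<i$, and
$c^-(i,f)$ only those with $j>i$.
Lemma~\ref{lem-moves}\eqref{it-transition} and symmetry give
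\begin{equation}
\label{eq-monotone}
c^+(i,f)\mid c^+(i+1,f),\qquad c^-(i,f)\mid c^-(i-1,f).
\end{equation}
Either one of these can be made an equality by a suitable choice of $f_i$.
Finally, \eqref{eq-index} gives
\begin{equation}
\label{eq-ratio}
h(i+1,f)/h(i,f)=c^+(i+1,f)/c^-(i,f).
\end{equation}

The \emph{forward range} of $X$ in $V=X\oplus Y$ is the least $r\geq1$ with
$L^-(t^rX\oplus Y)\cap t^rX\neq Dt^rx^-$, or $\infty$ if there is none. In
coordinates, it is the least $r$ with $c^-(i+r,f)\neq c^-(i,f)$, so it does
not depend on $Y$. Symmetrically, the \emph{backward range} is the least $r$
with $c^+(i-r,f)\neq c^+(i,f)$.

\begin{lemma}[Frames with a common cusp]
\label{lem-cusp}
Suppose $X$ is balanced in $V$, and consider the frames that share its cusp.
\begin{enumerate}
\item\label{it-finite-range}
If either range is finite, then the cusp is unbalanced in one of these
frames, of height $h(V)$.
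\item\label{it-infinite-range}
If both ranges are infinite, then $h(V)$ divides the heights of all these
frames. Any two of height $h(V)$ are joined by a chain of such frames of
height $h(V)$, in which neighbors have the form $V(i,f)$ and $V(i+1,f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $V=V(i,f)$. If the forward range $r$ is finite, increase $i$ one step
at a time, choosing $f_i$ at each step so that $c^+$ stays constant. These
choices do not affect the later values of $c^-$. By \eqref{eq-ratio} the
height is constant for $r$ steps, and after them $c^-\neq c^+$. This and
symmetry prove \eqref{it-finite-range}.

Now suppose both ranges are infinite, and put $c=c^\pm(i,f)$. Laurent
polynomials have finite support. So for every $f'$ we have $c^+(j,f')=c$ if
$j\ll0$, and $c^-(j,f')=c$ if $j\gg0$. We claim that for all $i'$ and $f'$,
$$
h(i',f')=h(V)\prod_{j\leq i'}\frac{c^+(j,f')}{c}
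\prod_{j\geq i'}\frac{c^-(j,f')}{c}.
$$
The ratio of the two sides is independent of $i'$ by \eqref{eq-ratio}, and
it does not involve $f'_{i'}$. So it is independent of $f'$ too, and it
equals $1$ at $V$. This proves the claim. By \eqref{eq-monotone} all the
factors are integral. So $h(V)$ divides $h(i',f')$, with equality just if
$c^+=c^-=c$.

Given two frames with $c^+=c^-=c$, increase $i$ for each, keeping $c^+=c$.
By \eqref{eq-monotone}, $c^-$ remains equal to $c$ as well. Eventually the
two frames have the same $i$, and their coefficients above $i$ vanish. Now
decrease $i$, keeping $c^-=c$. At each step this condition involves only the
coefficients from $i$ upward, so we may make the same choice of $f_i$ for
both. When $i$ is small enough the two frames coincide.
\end{proof}

\section{A criterion for elementary generation}
\label{sec-descent}

\noindent
In this section we reduce elementary generation over $D[t^{\pm1}]$ to a
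property of congruence subgroups over $D$. An \emph{ordering} of $D$ means a
total order on its group of fractional ideals, compatible with
multiplication, in which the integral ideals are well-ordered. The unit
ideal is then the least integral ideal. We write $\Gamma_0(m^2)$ for the
group of all $\smat abcd\in\SL_2(D)$ with $m^2\mid c$.

\begin{theorem}[Descent]
\label{thm-descent}
Suppose $D$ is a Euclidean domain that is additively generated by its units.
Suppose it has an ordering such that, for every non-unit $m\neq0$, the group
$\Gamma_0(m^2)$ is generated by its elements with $(d)<(m)$. Then
$\SL_2(D[t^{\pm1}])=\E_2(D[t^{\pm1}])$.
\end{theorem}

We assume these hypotheses for the rest of the section. A \emph{chain} is a
sequence of frames in which consecutive terms have a common cusp. Fix a
nonzero proper ideal $n$. Our aim is to remove the frames of height $n$ from
a chain. We call a frame \emph{low} if its height is less than $n$. Two low
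frames are in the same \emph{class} if a chain of low frames joins them. A
line is \emph{low} if its cusp is a cusp of some low frame. It then has a
well-defined class $[X]$, which depends only on its cusp.

\begin{lemma}
\label{lem-unbalanced}
In a non-flat frame $V$ of height $n$, all unbalanced lines are low and have
the same class.
\end{lemma}

\begin{proof}
By elementary divisors and unimodularity, we may write
$$
L^-=Du_1+Du_2,\qquad L^+=Dm^{-1}u_1+Dmu_2
$$
with $m\in D$ a non-unit. In the basis $u_1,u_2$, the group $\Gamma_0(m^2)$
preserves both lattices. Join distinct lines $X$ and $Y$ whenever
$(\omega(x^-,y^+))<(1)$. This graph is $\Gamma_0(m^2)$-invariant. By
lemma~\ref{lem-moves}\eqref{it-height}, joined lines are low and have the
same class.

If $\gamma\in\Gamma_0(m^2)$ has lower right entry $d$, then
$\omega(\gamma u_2,m^{-1}u_1)$ generates $(d/m)$. So $K\gamma u_2$ is joined
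to $Ku_1$ when $(d)<(m)$. Taking $\gamma=1$ shows that $Ku_1$ and $Ku_2$ lie
in one component. Every such $\gamma$ preserves this component, so all of
$\Gamma_0(m^2)$ does.

Let $Z$ be unbalanced, and write $z^+=\rho z^-$. Suppose first that
$(\rho)<(1)$. Extend $z^-$ to a basis $x,z^-$ of $L^-$. Then $Kx$ is joined
to $Z$. After adding a multiple of $z^-$ to $x$, we may suppose that the
$u_2$-coordinate of $x$ is prime to $m$. Then $x\in\Gamma_0(m^2)u_2$, so $Z$
lies in our component. If $(\rho)>(1)$, extend $z^+$ to a basis $z^+,y$ of
$L^+$, with the $m^{-1}u_1$-coordinate of $y$ prime to $m$. Then $Z$ is
joined to $Ky$, and $my\in\Gamma_0(m^2)u_1$.
\end{proof}

We write $[V]$ for this class. Balanced lines and flat frames are harder,
because they allow long sequences of moves at constant height. The next
lemma will force such sequences to end.

\begin{lemma}
\label{lem-ray}
Suppose $W_0,W_1,\dots$ are frames, each got from the previous one by a
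move. Suppose $\phi:\V\to K((t))$ is $K[t^{\pm1}]$-linear, that
$1\in\phi(L^+(W_0))$, and that $\phi(L^+(W_j))\sset t^jD[[t]]$ for all $j$.
Then $\phi(\Lambda)\sset D((t))$.
\end{lemma}

\begin{proof}
Put $P_j=(W_j)_{\geq0}$. It has codimension $j$ in $P_0$, and lies in the
kernel of the surjection $P_0\to K[[t]]/t^j$ induced by $\phi$. So it equals
this kernel. If $z\in\Lambda\cap P_0$ and $\phi(z)$ has order $j$, then
$z\in\Lambda\cap P_j\sset L^+(W_j)+tP_j$. So the lowest coefficient of
$\phi(z)$ lies in $D$. Multiplying by powers of $t$ gives the same
conclusion for every nonzero element of $\phi(\Lambda)$.

By hypothesis $\phi(\Lambda)$ contains some $u\in1+tK[[t]]$. Repeatedly
subtracting multiples of $u$ shows that $\phi(\Lambda)\sset uD((t))$. Each
of the modules $\Lambda$ and $R\cdot L^+(W_0)$ contains a nonzero
$D$-multiple of the other. So $u$ has bounded denominators. Also
$\phi(\Lambda)$ contains a nonzero constant, so $u^{-1}$ has bounded
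denominators too. For any prime of $D$, the least valuation of a coefficient
is additive on such series, by Gauss's lemma. It is at most $0$ for both $u$
and $u^{-1}$, hence is $0$ for both. Therefore $u\in D[[t]]$.
\end{proof}

We will use this together with the following observation. If $x,y$ is a
basis of $L^+(V)$ then $\det(x,y)\in R^*$, and so
\begin{equation}
\label{eq-trivial}
\Lambda\sset Rx+Ry\quad\Longrightarrow\quad
\Lambda=Rx+Ry\quad\Longrightarrow\quad h(V)=(1).
\end{equation}

\begin{lemma}
\label{lem-balanced}
If $V$ is a non-flat frame of height $n$ and $X\sset V$ is low, then
$[X]=[V]$.
\end{lemma}

\begin{proof}
Suppose $(V,X)$ is a counterexample. Then $X$ is balanced, and one of its
ranges is finite by lemma~\ref{lem-cusp}\eqref{it-infinite-range}. Using
$t\mapsto t^{-1}$ if necessary, we may take it to be the forward range $r$.
Choose a counterexample with $r$ as small as possible.

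Let $x,y$ be \emph{any} basis of $L^+(V)$ with $x\in X$, and use the
notation of lemma~\ref{lem-level}. Since $V$ is not flat, $Y$ is unbalanced
in $V$, and $[Y]=[V]$. Let $l\geq1$ be least such that $V_l$ is not flat. By
lemma~\ref{lem-level} and the definition of $r$, we have $l\leq r$ and
$h(V_l)=n$. If $l=r$, then $t^lX$ is unbalanced in $V_l$. If $l<r$, then it
is balanced with forward range $r-l$. Either way $[V_l]=[X]\neq[Y]$, using
the minimality of $r$ in the second case.

It follows that $Y$ is balanced in $V_l$, so $t^lx,y$ is a basis of
$L^+(V_l)$. As $V_l$ is not flat, $t^lX$ must be unbalanced, and so $l=r$.
Thus
\begin{equation}
\label{eq-segment}
L^+(V_i)=Dt^ix+Dy\qquad\hbox{for }0\leq i\leq r.
\end{equation}
Furthermore, $(V_r,Y)$ is another counterexample, and its forward range is
also $r$. Indeed $t^iY\oplus t^rX=t^iV_{r-i}$, and $L^-(V_{r-i})\cap Y$
equals $Dy$ for $0\leq i<r$ but not for $i=r$.

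So we can repeat the argument forever, choosing a new second basis vector
each time. Define
$$
x_0=x,\qquad x_1=y,\qquad x_{j+2}=x_{j+1}+t^rx_j.
$$
By induction, $(Kx_j\oplus Kx_{j+1},Kx_j)$ is a counterexample of forward
range $r$, and $x_j,x_{j+1}$ is a basis of its lattice $L^+$. For
$0\leq i\leq r$ put $W_{rj+i}=Kt^ix_j\oplus Kx_{j+1}$. By
\eqref{eq-segment}, the lattice $L^+(W_{rj+i})$ has basis $t^ix_j,x_{j+1}$.

Let $\mu\in t^rD[[t]]$ be the solution of $\mu^2=\mu+t^r$, and define $\phi$
by $\phi(x)=1$ and $\phi(y)=\mu$. Then $\phi(x_j)=\mu^j$, so
lemma~\ref{lem-ray} applies. It shows that $f+g\mu\in D((t))$ whenever
$fx+gy\in\Lambda$. Starting from the basis $x,x+y$ instead gives
$f+g(\mu-1)\in D((t))$. Hence $f,g\in R$. Now \eqref{eq-trivial} contradicts
$h(V)=n$.
\end{proof}

The \emph{Farey graph} of $V$ has the lines of $V$ as vertices, two being
adjacent if they are spanned by the members of a basis of $L^+(V)$. It is
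connected because $D$ is Euclidean. The neighbors of $Kx$ are the lines
$K(y+ax)$ with $a\in D$. They form a connected subgraph because $D$ is
additively generated by its units. So the Farey graph remains connected
after removing any set of pairwise non-adjacent vertices.

\begin{lemma}
\label{lem-all-frames}
Let $V$ be any frame of height $n$. Of any two adjacent lines in its Farey
graph, at least one is low. All low lines of $V$ have the same class.
\end{lemma}

\begin{proof}
For non-flat $V$ this follows from lemmas \ref{lem-unbalanced}
and~\ref{lem-balanced}. So suppose $V$ is flat, and let $x,y$ be a basis of
$L^+(V)$. Assume for the moment that all the frames $Kt^jx\oplus Ky$ and
$Kx\oplus Kt^jy$ with $j\geq0$ are flat. By lemma~\ref{lem-level}, we may
apply lemma~\ref{lem-ray} to these two sequences, taking $\phi$ to be the
$x$-coordinate and the $y$-coordinate respectively. This gives
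$\Lambda\sset Rx+Ry$, contrary to \eqref{eq-trivial}.

So one of the sequences has a first non-flat term. By lemma~\ref{lem-level}
it has height $n$, and its two displayed lines are not both balanced.
Therefore at least one of $Kx$ and $Ky$ is low. If both are, then they have
the same class by lemma~\ref{lem-balanced}. Since the low lines form a
connected subgraph, the lemma follows.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-descent}]
Assign to each frame of height $n$ the class of its low lines. We claim that
two frames of height${}\leq n$ with a common cusp have the same class. This
is clear if the cusp is low. Otherwise both frames have height $n$. By
lemma~\ref{lem-unbalanced}, the cusp is balanced in every frame of height
$n$ to which it belongs. So its ranges are infinite, by
lemma~\ref{lem-cusp}\eqref{it-finite-range}. By
lemma~\ref{lem-cusp}\eqref{it-infinite-range} we may suppose that the frames
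are $X\oplus Y$ and $tX\oplus Y$, with $X$ spanning the cusp. Their heights
are equal and $X$ is balanced, so $\omega(x^+,y^+)$ is a unit. Then $Y$ is
low by lemma~\ref{lem-all-frames}, which proves the claim. Consequently, two
low frames that are joined by a chain of frames of height${}\leq n$ are also
joined by a chain of low frames.

Now let $g\in\SL_2(R)$. The frames $K^2$ and $gK^2$ have height $(1)$. Some
chain joins them, because $\GL_2(K[t^{\pm1}])$ is generated by triangular
matrices. Choose one whose greatest height is as small as possible. Since
$n$ was arbitrary, all its terms have height $(1)$.

If $h(V)=(1)$ then $\Lambda=\bigoplus_i t^i(\Lambda\cap V)$. So a basis of
$\Lambda\cap V$ gives an element $g_V\in\GL_2(R)$, unique up to $\GL_2(D)$.
If two such frames have a common cusp, we can choose both first basis
vectors in it. Then $g_V^{-1}g_{V'}$ is triangular. Hence $g$ is a product
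of elementary and diagonal matrices over $R$. As $\det g=1$, it lies in
$\E_2(R)$.
\end{proof}

\section{Local rings and prime fields}
\label{sec-positive}

\noindent
We apply theorem~\ref{thm-descent} twice. The first application is needed in
order to define $\psi$. We believe it goes back to \cite{BM}, and we claim no
novelty for it.

\begin{corollary}
\label{cor-local}
If $D$ is a discrete valuation ring, then
$\SL_2(D[t^{\pm1}])=\E_2(D[t^{\pm1}])$.
\end{corollary}

\begin{proof}
Order the ideals by their valuations. Every element of $\Gamma_0(m^2)$ has
$d\in D^*$, and every element of $D$ is a sum of at most two units.
\end{proof}

The second uses the following theorem of Vaserstein \cite{Vaserstein}, whose
proof was corrected by Liehl \cite{Liehl}.

\begin{theorem}[Vaserstein, Liehl]
\label{thm-Vaserstein}
Suppose $D$ is a ring of $S$-integers in a global function field, with $D^*$
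infinite, and $I,J$ are nonzero ideals. Then $e_{12}(I)$ and $e_{21}(J)$
generate the group of all $\smat abcd\in\SL_2(D)$ with $b\in I$, $c\in J$
and $a\equiv d\equiv1$ modulo $IJ$.
\qed
\end{theorem}

We combine it with an induction on primes, as in Tate's computation of
$K_2(\Q)$ \cite[\S11]{Milnor}.

\begin{theorem}
\label{thm-prime-field}
$\SL_2(R)=\E_2(R)$ for $R=\F_p[s^{\pm1},t^{\pm1}]$.
\end{theorem}

\begin{proof}
The ring $D=\F_p[s^{\pm1}]$ is Euclidean and additively generated by its
units. List its primes in order of nondecreasing degree. Compare fractional
ideals first by the sum of their exponents. Break ties by the exponent of
the last prime at which they differ. This is an ordering of $D$.

Consider the homomorphism $\Gamma_0(m^2)\to(D/m^2)^*$ given by $d$. By
theorem~\ref{thm-Vaserstein}, with $I=D$ and $J=(m^2)$, its kernel is
generated by elements with $d=1$. Every $d\in D$ prime to $m$ occurs as a
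lower right entry. So by theorem~\ref{thm-descent}, it suffices to show that
$(D/m^2)^*$ is generated by the elements $d$ prime to $m$ with $(d)<(m)$.

If $m$ is not prime then every prime is less than $(m)$, so this is clear.
Suppose $m$ is prime of degree $e$, with root $\theta$, and put
$F=\F_p(\theta)$. It is enough to show that $s$ and the nonzero polynomials
of degree${}<e$ generate $(D/m^2)^*$. The map
$f\mapsto\bigl(f(\theta),f'(\theta)/f(\theta)\bigr)$ identifies this group
with $F^*\times F$. The two factors have coprime orders, so we may treat
them separately. Our polynomials map onto $F^*$. If $e=1$, then the image
$1/\theta$ of $s$ generates the additive group $F=\F_p$. This is the step
that requires a prime field.

Now let $e\geq2$. The rule $f(\theta)\mapsto f'(\theta)$, for $\deg f<e$,
defines an $\F_p$-linear map $\delta:F\to F$. Write it as
$\delta(z)=\sum_{i<e}a_iz^{p^i}$. If the values $\delta(z)/z$ do not
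generate $F$, then there is $c\in F^*$ such that every $c\,\delta(z)/z$ has
trace~$0$. That is,
$$
\sum_{i,j<e}(ca_i)^{p^j}z^{p^{i+j}-p^j}=0\qquad\hbox{for all }z\in F^*.
$$
Base $p$ expansions show that $p^u+p^v$ modulo $p^e-1$ determines the
unordered pair $u,v$ modulo $e$. So the characters of $F^*$ that appear here
with $i\neq0$ are distinct and nontrivial. By independence of characters,
$a_i=0$ for $i\neq0$. Then $\delta$ is multiplication by a constant, which
contradicts $\delta(1)=0$ and $\delta(\theta)=1$.
\end{proof}

\section{The reciprocity law}
\label{sec-reciprocity}

\noindent
In this section and the next, $k$ is any field, $D=k[s^{\pm1}]$ and
$K=k(s)$. The symbol $\p$ denotes a maximal ideal of $D$. We write $\Omega$
for $K\,ds$ and $\Res_\p:\Omega\to k$ for the residue, including the trace
to $k$. It sends $d\log f$ to the integer $v_\p(f)\deg\p$. So it induces a
map $\Omega/d\log K^*\to k/\Z$.

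We call a vertex $(P,N)$ of $T_+\times T_-$ \emph{even} if $P$ and $N$ have
the same type. Frames are even. Each square has exactly two even corners,
and they are opposite. A cellular $1$-chain with integer coefficients is
\emph{admissible} if all its even vertices are frames. It is
\emph{$\p$-integral} if also their heights are prime to~$\p$.

\begin{theorem}[Reciprocity]
\label{thm-reciprocity}
There is an $\SL_2(R)$-invariant homomorphism $\eta$ from the group of
admissible $1$-cycles to $\Omega/d\log K^*$, such that in $k/\Z$ we have
\begin{enumerate}
\item\label{it-sum}
$\sum_\p\Res_\p\eta(\gamma)=0$ for every admissible cycle $\gamma$;
\item\label{it-local}
$\Res_\p\eta(\gamma)=0$ if $\gamma$ is $\p$-integral.
\end{enumerate}
\end{theorem}

The idea is to fill $\gamma$ with squares. For each square we multiply the
logarithmic derivatives of the heights of its even corners, and then we sum
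over the squares. The poles coming from interior vertices cancel. Some
interior vertices may not be frames, so we will first perturb one tree
relative to the other.

Orient the edges of both trees from type $0$ to type~$1$. Since
$T_+\times T_-$ is contractible and $2$-dimensional, $\gamma$ is the
boundary of a unique finite sum
\begin{equation}
\label{eq-filling}
\sum n_{\sigma\tau}\;\sigma\times\tau,
\end{equation}
where $\sigma$ and $\tau$ are edges of $T_+$ and $T_-$. At a vertex
$v=(P,N)$, consider the matrix $(n_{\sigma\tau})$ with $\sigma\ni P$ and
$\tau\ni N$. Up to sign, its row and column sums are the coefficients of
$\sigma\times N$ and $P\times\tau$ in $\gamma$. In particular they vanish if
$v$ is not on~$\gamma$.

For a finite set $\eps$ of variables, let $S$ be the localization of
$D[\eps]$ at the polynomials with constant term~$1$. It is a noetherian
unique factorization domain. An element of $S$ is a unit just if its value
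at $\eps=0$ is a unit of $D$. We write $\doteq$ for equality up to units. A
\emph{perturbation} is an element $\xi\in\SL_2(S[t^{\pm1}])$ that equals $1$
at $\eps=0$.

Let $v=(P,N)$ be even. Write $P=g_+K[t]^2$ and $N=g_-t^{-1}K[t^{-1}]^2$,
where $g_\pm\in\GL_2(R)$ have determinants of the same degree in $t$.
Consider the addition map
\begin{equation}
\label{eq-Toeplitz}
\xi g_+S[t]^2\ \oplus\ g_-t^{-1}S[t^{-1}]^2\ \longrightarrow\ S[t^{\pm1}]^2.
\end{equation}
Divide both sides by $t^jS[t]^2\oplus t^{-j-1}S[t^{-1}]^2$, with $j$ large.
The result is a map between projective $S$-modules of rank $4j$. We write
$\Delta_v\in S$ for its determinant, which is defined up to a unit. It
generates the zeroth Fitting ideal of the cokernel of \eqref{eq-Toeplitz}.
So it is independent of the choices and commutes with specialization. If $v$
is a frame, then $\Delta_v(0)$ generates $h(v)$.

We call $\xi$ \emph{generic} for a square with even corners $v,v'$ if
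$\Delta_v$ and $\Delta_{v'}$ are nonzero and have no common factor in $S$.

\begin{lemma}
\label{lem-generic}
Suppose $\xi$ and $\xi'$ are perturbations in disjoint sets of variables. If
either is generic for a square, then so is $\xi\xi'$. For any finite set of
squares, some perturbation is generic for all of them.
\end{lemma}

\begin{proof}
Suppose $\xi$ is generic; the other case is the same. A common factor of the
two determinants for $\xi\xi'$ becomes a unit when the variables of $\xi'$
are set to $0$. So it is a unit. This proves the first claim, and reduces
the second to the case of one square.

Let $(P_0,N_0)$ and $(P_1,N_1)$ be the frames $K^2$ and $K\oplus tK$. After
translating by $\SL_2(R)$, we may suppose that the even corners are
$(gP_i,N_i)$, with $g\in\gend{G_0(D),G_1(D)}$. Write
$g=u_1(a_1)\cdots u_r(a_r)$, where each $u_j$ parameterizes an upper or lower
root group of $G_0$ or $G_1$. Put
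$$
g_j=u_1(a_1+\eps_1)\cdots u_j(a_j+\eps_j),\qquad\xi=g_rg^{-1}.
$$
Let $\Delta_i^{(j)}\in D[\eps_1,\dots,\eps_j]$ be the determinant attached
to $(g_jP_i,N_i)$. We claim that $\Delta_0^{(j)}$ and $\Delta_1^{(j)}$ are
nonzero and coprime. For $j=0$ they are units. If $u_j$ lies in $G_i$, then
it fixes $P_i$, so $\Delta_i^{(j)}\doteq\Delta_i^{(j-1)}$ does not involve
$\eps_j$. And $\Delta_{1-i}^{(j)}$ specializes to $\Delta_{1-i}^{(j-1)}$ at
$\eps_j=-a_j$. The claim follows by induction.
\end{proof}

The square in the next lemma is the source of the reciprocity law.

\begin{lemma}[The determinantal identity]
\label{lem-minors}
Let $v=(P,N)$ be even, and let $\sigma$ and $\tau$ range over finite sets of
edges at $P$ and $N$. Suppose $\xi$ is generic for all the
$\sigma\times\tau$, and write $v_{\sigma\tau}$ for the corner opposite $v$.
Then there is a matrix with entries
$\beta_{\sigma\tau}\doteq\Delta_{v_{\sigma\tau}}$ whose $2\times2$ minors are
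all divisible by $\Delta_v^2$.
\end{lemma}

\begin{proof}
Since $\Delta_v\neq0$, the two summands in \eqref{eq-Toeplitz} span
complementary subspaces $\tilde P$ and $\tilde N$ over the fraction field of
$S$. So they come from the frame $\tilde V=\tilde P\cap t\tilde N$ over that
field. Let $L^+$ and $L^-$ be the projections to $\tilde V$ of
$\xi g_+S[t]^2$ and $g_-S[t^{-1}]^2$. They are free $S$-modules of rank~$2$.

For each height one prime $\q$ of $S$, section~\ref{sec-frames} applies to
the principal ideal domain $S_\q$. There $\tilde V$ has height $(\Delta_v)$,
and its two lattices are the localizations of $L^\pm$. The edges $\sigma$
and $\tau$ are given by primitive vectors over $D$. These give vectors
$y_\sigma\in L^+$ and $x_\tau\in L^-$ which are primitive at every $\q$. By
\eqref{eq-move}, the perturbed vertex $v_{\sigma\tau}$ is got from $\tilde V$
by the move along these two vectors. (They are independent because
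$\Delta_{v_{\sigma\tau}}\neq0$.) Put
$\beta_{\sigma\tau}=\Delta_v\,\omega(x_\tau,y_\sigma)$. Applying
lemma~\ref{lem-moves} at every $\q$ shows that
$\beta_{\sigma\tau}\doteq\Delta_{v_{\sigma\tau}}$, and that $\omega$ is
$S$-valued on each of $L^\pm$. Finally,
\[
\beta_{\sigma\tau}\beta_{\sigma'\tau'}-\beta_{\sigma\tau'}\beta_{\sigma'\tau}
=\Delta_v^2\;\omega(x_\tau,x_{\tau'})\,\omega(y_\sigma,y_{\sigma'}).
\qedhere
\]
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-reciprocity}]
Let $\partial$ be the derivation $s\,d/ds$, extended to kill the variables
$\eps$, and write $\dot f=\partial f/f$. Given $\gamma$, take finite sets of
edges of $T_+$ and $T_-$ containing those that occur in \eqref{eq-filling}.
Choose $\xi$ generic for all products of these edges. Define
$$
Q=\sum n_{\sigma\tau}\,\dot\Delta_v\,\dot\Delta_{v'},
$$
where $v$ and $v'$ are the even corners of $\sigma\times\tau$.

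Order the variables, and let $\delta_v\in K^*$ be the coefficient of the
lexicographically least monomial in the power series of $\Delta_v$. The
lexicographic valuation has residue field $K$. Each $\dot\Delta_v$ lies in
its valuation ring, and reduces to $\dot\delta_v$. We define
\begin{equation}
\label{eq-eta}
\eta(\gamma)=\sum n_{\sigma\tau}\,\dot\delta_v\,\dot\delta_{v'}\,\frac{ds}{s}.
\end{equation}
Multiplying $\Delta_v$ by a unit multiplies $\delta_v$ by an element of
$D^*=k^*s^\Z$, and so adds an integer to $\dot\delta_v$. This changes
$\eta(\gamma)$ by an element of $d\log K^*$. At $s=0$ and $s=\infty$, every
$\dot\delta_v$ is regular and takes an integer value. So \eqref{eq-eta} has
integer residues at these two points, and the residue theorem on the
projective line gives \eqref{it-sum}.

Now we locate the poles of $Q$. For each even vertex $v$ of the filling, use
lemma~\ref{lem-minors} to define
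$$
\Pi_v=\prod\beta_{\sigma\tau}^{\,n_{\sigma\tau}},
\qquad
u_v=\prod\bigl(\Delta_{v_{\sigma\tau}}/\beta_{\sigma\tau}\bigr)^{n_{\sigma\tau}}
\in S^*,
$$
the products being over the squares at $v$. Put
$Q'=Q-\sum_v\dot\Delta_v\dot u_v$. Let $\q$ be a height one prime of $S$. By
genericity it divides at most one of the two determinants of each square.
Collecting the terms of $Q$ according to that corner gives
\begin{equation}
\label{eq-polar}
Q'\equiv\sum_{v\,:\,\q\mid\Delta_v}\dot\Delta_v\,\dot\Pi_v\pmod{S_\q}.
\end{equation}
Suppose $\q\mid\Delta_v$. Then the $\beta_{\sigma\tau}$ at $v$ are units of
$S_\q$. Fixing any $\sigma_0$ and $\tau_0$, lemma~\ref{lem-minors} gives
$$
\beta_{\sigma\tau}\equiv
\beta_{\sigma\tau_0}\,\beta_{\sigma_0\tau}/\beta_{\sigma_0\tau_0}
\pmod{\Delta_v^2S_\q}.
$$
So $\Pi_v$ modulo $\Delta_v^2$ depends only on the row and column sums of
$(n_{\sigma\tau})$ at $v$. The same is then true of $\dot\Pi_v$ modulo
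$\Delta_v$. Since $\dot\Delta_v\in\Delta_v^{-1}S$, we conclude that
\begin{equation}
\label{eq-sums}
\dot\Delta_v\dot\Pi_v\bmod S_\q
\ \hbox{ depends only on the row and column sums at }v.
\end{equation}
These sums vanish if $v$ is not on $\gamma$, and then the term of $v$ in
\eqref{eq-polar} lies in $S_\q$. Since $S$ is normal, $Q'$ lies in the ring
got from $S$ by inverting the $\Delta_v$ with $v$ on~$\gamma$.

For these $v$ we have $(\Delta_v(0))=h(v)\neq0$. So $Q'$ has a value
$Q'(0)\in K$, and this value is regular at every $\p$ for which $\gamma$ is
$\p$-integral. Reducing the definition of $Q'$ by the lexicographic valuation
gives
\begin{equation}
\label{eq-value}
\eta(\gamma)\equiv Q'(0)\,\frac{ds}{s}\pmod{d\log K^*}.
\end{equation}
This proves \eqref{it-local}. It also shows that $\eta(\gamma)$ does not
depend on the order of the variables.

If $\xi$ and $\xi'$ are both generic, then so is $\xi\xi'$. For one order of
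its variables, $\xi\xi'$ has the same $\delta_v$'s as $\xi$. For another, it
has the same ones as $\xi'$. So $\eta(\gamma)$ is independent of $\xi$. Using
one perturbation for several cycles shows that $\eta$ is additive. Finally,
for $g\in\SL_2(R)$, the determinant of $gv$ for $g\xi g^{-1}$ equals that of
$v$ for $\xi$. So $\eta(g\gamma)=\eta(\gamma)$.
\end{proof}

\section{The character $\psi$}
\label{sec-character}

\noindent
We now define $\psi$ and evaluate it on the Cohn matrices. Write $o$ and
$o'$ for the frames $K^2$ and $K\oplus tK$. They have height $(1)$ and are
opposite corners of a square.

\begin{proof}[Proof of theorem~\ref{thm-character}]
Let $g\in\SL_2(R)$. By corollary~\ref{cor-local} and \eqref{eq-generators},
for each $\p$ we can write $g$ as a product of elements of $G_0(D_\p)$ and
$G_1(D_\p)$. These groups fix $o$ and $o'$ respectively, and preserve the
$\p$-parts of heights. So there is a $\p$-integral edge path $\gamma_\p$ from
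$o$ to $go$. Choose also any admissible path $\gamma$ from $o$ to $go$, and
define
$$
\psi(g)=\sum_\p\Res_\p\eta(\gamma-\gamma_\p)\ \in\ k/\Z.
$$
By theorem~\ref{thm-reciprocity}\eqref{it-local}, the term of $\p$ does not
depend on $\gamma_\p$. It vanishes if $\gamma$ is $\p$-integral, which is the
case for almost all $\p$. By theorem~\ref{thm-reciprocity}\eqref{it-sum}, the
sum does not depend on $\gamma$. Given paths for $g$ and $g'$, we may use
$\gamma+g\gamma'$ and $\gamma_\p+g\gamma'_\p$ for $gg'$. So the invariance of
$\eta$ shows that $\psi$ is a homomorphism. If $g\in\E_2(R)$, then by
\eqref{eq-generators} we can take $\gamma$ to be $\p$-integral for all $\p$
at once. So $\psi(g)=0$.

Now take $g=C_\lambda$, and use the notation $m$ and $c$ of
example~\ref{ex-Cohn}. Put
$$
x=(0,1)/m,\qquad y=(m,t)/m,\qquad V=Kx\oplus Ky.
$$
This frame contains $c=m(y-x)$, and on it $\omega=\det$. So $gV=V$. The move
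$Ktx\oplus Ky$ of $V$ is $o'$. The vectors $y-tx$ and $t^{-1}y-x$ lie in
$\Lambda$, so unimodularity gives
$$
L^+(V)=Dmx+Dy,\qquad L^-(V)=Dx+Dmy.
$$
As $\omega(x,y)=-1/m$, lemma~\ref{lem-moves}\eqref{it-height} shows that
$h(V)=(m)$. Also $gx=x+\lambda c$, and therefore
\begin{equation}
\label{eq-cross-height}
h(Ktgx\oplus Ky)=\bigl(m\,\omega(gx,y)\bigr)=(1-\lambda m).
\end{equation}

Write $V=(P,N)$. Let $\sigma$ be the edge at $P$ given by $Ky$, and $\tau$
the edge at $N$ given by $Kx$. Choose a path $\alpha$ from $o$ to $V$ whose
even vertices are $o$, $o'$ and $V$, and whose last edge is $P\times\tau$.
Take $\gamma=\alpha-g\alpha$. Only $\p=(m)$ contributes to $\psi(g)$.

We apply the proof of theorem~\ref{thm-reciprocity} to $\gamma-\gamma_\p$,
including $\sigma$, $\tau$ and $g\tau$ among the chosen edges. The only frame
on this cycle whose height is divisible by $\p$ is $V$. The row and column
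sums at $V$ are the same as those of
$\pm(\sigma\times g\tau-\sigma\times\tau)$, with a sign that does not depend
on $\lambda$. Put $b=\beta_{\sigma,g\tau}/\beta_{\sigma\tau}$. At $\eps=0$
its denominator is a unit of $D$, and by \eqref{eq-cross-height} its
numerator generates $(1-\lambda m)$. So $b$ is a unit in the local ring of
$S$ at $(\p,\eps)$. By \eqref{eq-polar} and \eqref{eq-sums}, the function
$Q'\mp\dot\Delta_V\dot b$ lies in this local ring. Now \eqref{eq-value} gives
$$
\psi(C_\lambda)
=\pm\Res_{s=1}\Bigl(\frac{s}{s-1}\cdot\frac{-\lambda s}{1-\lambda(s-1)}
\cdot\frac{ds}{s}\Bigr)=\mp\lambda
$$
in $k/\Z$. Replacing $\psi$ by $-\psi$ if necessary finishes the proof.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-main}]
If $k=\F_p$, this is theorem~\ref{thm-prime-field}. Otherwise $k/\Z\neq0$,
and theorem~\ref{thm-character} shows that some $C_\lambda$ lies outside
$\E_2(R)$.
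\end{proof}

\section{$\G_A(\Z)\to\G_A(\Q)$ is not injective}
\label{sec-not-injective}

\noindent
In this section $A$ has type $\tilde A_1$ and $R=\Z[t^{\pm1}]$. Let
$\mathcal F$ be the simplicial $2$-complex whose vertices are the unimodular
vectors in $R^2$, up to units. Its edges are the bases, and all triangles are
filled in. Hutchinson \cite{Hutchinson} related the fundamental group of this
complex to the relations in $\E_2$. We need only a simple form of that
connection, which we prove below.

Put $f=1+2t+2t^2+t^3$ and $\bar f=f(-t)$. Then $1-f\bar f=t^6$, so
$$
v_1=(1,0),\qquad v_2=(0,1),\qquad v_3=(1,\bar f),\qquad v_4=(f,1)
$$
form a closed edge path. It corresponds to a Dennis--Stein symbol.

\begin{lemma}
\label{lem-loop}
This loop has infinite order in $H_1(\mathcal F)$.
\end{lemma}

\begin{proof}
We show that it winds around a frame of height $(2)$. For a unimodular
$z=(z_1,z_2)$ put
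$$
\alpha_z=t(z_1-z_2),\qquad\beta_z=z_1-(1+2t)z_2,
\qquad\rho_z=\beta_z/\alpha_z.
$$
Send $z$ to the point $\bigl(\rho_z(0),\rho_z(\infty)\bigr)$ of
$\mathbb P^1(\Q)\times\mathbb P^1(\Q)$. We claim that the images of adjacent
vertices $z,w$ agree in at least one coordinate.

Multiplying $z$ by a power of $t$, we may suppose that $\alpha_z$ and
$\beta_z$ are polynomials, not both vanishing at $0$. Let $d_z$ be the larger
of their degrees, and do the same for $w$. If the claim fails, then
$\alpha_z\beta_w-\beta_z\alpha_w$ has nonzero constant term and degree
$d_z+d_w$. But it equals $-2t^2\det(z,w)$, which is $\pm2$ times a power of
$t$. So all four polynomials are constants. Since $\alpha\equiv t\beta$
modulo~$2$, all four constants are even. Then
$\alpha_z\beta_w-\beta_z\alpha_w$ is divisible by~$4$, a contradiction.

So $\mathcal F$ maps simplicially to the complex on
$\mathbb P^1(\Q)\times\mathbb P^1(\Q)$ whose simplices are the finite subsets
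of rows and of columns. By the nerve theorem, this complex is homotopy
equivalent to the complete bipartite graph on the rows and columns. For
$v_1,\dots,v_4$ the functions $\rho$ are
$$
\frac1t,\qquad\frac{1+2t}{t},\qquad
\frac{2-3t+2t^2}{2-2t+t^2},\qquad\frac{2+t}{2+2t+t^2}.
$$
So the four images are $(\infty,0)$, $(\infty,2)$, $(1,2)$ and $(1,0)$. The
loop goes once around a $4$-cycle of the bipartite graph.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-not-injective}]
Let $\tilde{\mathcal F}$ be the universal cover of the component of $v_1$,
and choose a lift $\tilde v_1\tilde v_2$ of the edge $v_1v_2$. Lift the
action of $e_{12}(R)$ so that it fixes $\tilde v_1$, and that of $e_{21}(R)$
so that it fixes $\tilde v_2$.

For $u\in R^*$ let $\Theta_\pm$ be the triangles with vertices $v_1$, $v_2$
and $(\pm u,1)$. The matrix $e_{12}(u)$ sends $\Theta_-$ to $\Theta_+$, and
$e_{21}(-u^{-1})$ sends $\Theta_+$ to $\Theta_-$. The lifted maps do the same
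to the lifted triangles on $\tilde v_1\tilde v_2$. Hence every Weyl word
exchanges $\tilde v_1$ and $\tilde v_2$. It follows that each relator in
example~\ref{ex-Tits} fixes $\tilde v_1$ or $\tilde v_2$. It also acts as a
deck transformation, so it acts trivially. Therefore $\G_A(\Z)$ acts on
$\tilde{\mathcal F}$.

This action is transitive on oriented edges, because $e_{12}(R)$ is
transitive on the neighbors of $\tilde v_1$ and $n(1)$ reverses an edge. Let
$\vartheta$ be the deck transformation given by our loop. Choose
$g\in\G_A(\Z)$ that agrees with $\vartheta$ on $\tilde v_1$ and $\tilde v_2$.
Its image in $\SL_2(R)$ is diagonal, hence equal to the image of some
$n(u)n(1)^{-1}$. This word fixes $\tilde v_1$ and $\tilde v_2$, so we may
suppose that $g$ has trivial image. Then $g$ acts as $\vartheta$, and has
infinite order by lemma~\ref{lem-loop}.

By example~\ref{ex-Tits}, the image of $g$ in $\G_A(\Q)$ lies in the torus.
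It preserves the lattices in the two fundamental representations, so it acts
by $\pm1$ on their highest weight vectors. Therefore $g^2$ lies in the kernel
of $\G_A(\Z)\to\G_A(\Q)$.
\end{proof}

\section{The hyperbolic groups of rank two}
\label{sec-hyperbolic}

\noindent
In this section we prove theorem~\ref{thm-hyperbolic}. In hyperbolic type,
the exponent $2$ of lemma~\ref{lem-minors} is replaced by the Cartan
integers. This leads to a maximum principle for heights.

Put $m_1=-A_{12}=-\langle\alpha_1^\vee,\alpha_2\rangle$ and $m_2=-A_{21}$, so
$m_1m_2>4$. We use the standard structure theory of $G=\G_A(\Q)$
\cite[ch.~7]{Marquis}. Write $B^\pm=TU^\pm$ for its Borel subgroups,
$\varphi_i:\SL_2(\Q)\to G$ for the maps given by the simple roots, and
$P_i^\pm$ for the corresponding parabolic subgroups. The cosets in $G/B^\pm$
are the edges of a tree $T_\pm$. Its vertices of type $1$ are the cosets of
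$P_2^\pm$, and those of type $2$ are the cosets of $P_1^\pm$. Even vertices
and fillings in $T_+\times T_-$ are defined as in
section~\ref{sec-reciprocity}.

Let $\Gamma$ be the stabilizer of $M_\Z$, and $E$ its subgroup generated by
the $\varphi_i(\SL_2(\Z))$. As in section~\ref{sec-frames}, $E$ is transitive
on the edges of each tree. An element of $\Gamma\cap B^\pm$ acts triangularly
on $M_\Z$, so its $T$-component acts by $\pm1$ on every weight space. The
weights of $M$ span a subgroup of finite index in the weight lattice, since
$\det A\neq0$. So this $T$-component has order at most~$2$. In particular the
kernel of $G\to\GL(M)$, which lies in $B^+\cap B^-=T$, is finite. So it
suffices to show that $\Gamma$ is not finitely generated.

Let $w_i$ be a highest weight vector of the $i$th fundamental module, and
$w_i^*$ the corresponding coordinate function. For a square $(g_+B^+,g_-B^-)$
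with $g_\pm\in\Gamma$, put
$$
\Delta_i=\bigl|w_i^*(g_-^{-1}g_+w_i)\bigr|.
$$
By the previous paragraph this is well-defined and $\Gamma$-invariant. It is
an integer, since we may take $g_\pm\in E$. It depends only on the even
corner of type $i$, since $\varphi_j(\SL_2(\Z))$ fixes $w_i$ and $w_i^*$ for
$j\neq i$. We define the height of that corner to be
$H=\Delta_i^{\sqrt{m_i}}$.

Suppose $v$ is an even vertex of type~$1$ with $\Delta_1\neq0$; type~$2$ is
symmetric. Let $Y$ be the lattice spanned by $w_2$ and $f_2w_2$. Let $Y^*$ be
its dual, extended by zero on the other weight spaces. The link of $v$ is a
complete bipartite graph. Its vertices correspond to the primitive vectors
$a\in L^+=g_+Y$ and $b\in L^-=g_-Y^*$, up to sign. The square given by $a$
and $b$ has $\Delta_2=|b(a)|$.

Since $\Delta_1\neq0$, the Birkhoff decomposition gives
\begin{equation}
\label{eq-Birkhoff}
g_-^{-1}g_+=u_-\;\varphi_1\bigl(\diag(\delta,\delta^{-1})\bigr)\,
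\varphi_2(l)\;u_+,\qquad|\delta|=\Delta_1,
\end{equation}
with $l\in\SL_2(\Q)$, and $u_\pm$ in the unipotent radical of $P_2^\pm$.
These radicals fix $Y$ and $Y^*$ pointwise, respectively. So the pairing
between $L^-$ and $L^+$ has matrix $\diag(1,\delta^{m_1})\,l$, of determinant
$\pm\Delta_1^{m_1}$. We may therefore regard $L^\pm$ as two lattices of
covolume $1$ in one real plane, in such a way that
$$
\Delta_2=\Delta_1^{m_1/2}\,\bigl|\det(a,b)\bigr|.
$$
Let $\Phi_v$ be the subgraph of the link with all its vertices, and with the
edges for which $|\det(a,b)|<1/2$.

\begin{lemma}[Maximum principle]
\label{lem-forest}
\leavevmode
\begin{enumerate}
\item\label{it-convex}
If $z'$ and $z''$ are distinct neighbors of $z$ in $\Phi_v$, then
$\|z\|<\max(\|z'\|,\|z''\|)$ for every seminorm with $\|z\|>0$. In
particular, $\Phi_v$ is a forest.
\item\label{it-descending}
There is a constant $H_0>0$ such that if $H(v)\geq H_0$, then $\Phi_v$
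contains every square at $v$ whose opposite corner has height${}\leq H(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\det(z',z'')\,z=\det(z,z'')\,z'-\det(z,z')\,z''$. Here
$\det(z',z'')$ is a nonzero integer, which gives the inequality. A vertex of
greatest Euclidean norm on a circuit would violate it. For
\eqref{it-descending}, the assumption
$\Delta_2^{\sqrt{m_2}}\leq\Delta_1^{\sqrt{m_1}}$ gives
$$
|\det(a,b)|\leq\Delta_1^{\sqrt{m_1/m_2}\,-\,m_1/2}.
$$
The exponent is negative because $m_1m_2>4$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-hyperbolic}]
Let $o$ be the vertex $(P_1^+,P_1^-)$, which has height~$1$. Suppose $\Gamma$
is finitely generated. Then there is $H_1\geq\max(H_0,1)$ such that any two
points of $\Gamma o$ are joined by an edge path whose even vertices have
height${}\leq H_1$.

Let $q$ be a large integer and $N=q^{m_1}$. Take
$$
g_+=1,\qquad
g_-^{-1}=\varphi_1\smat{q^2}{-1}{1}{0},\qquad
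y=\varphi_1\smat{1}{q^{-2}}{0}{1}.
$$
In \eqref{eq-Birkhoff} we have $\delta=q^2$, $l=1$ and $u_+=y^{-1}$. The even
corners of this square are $o$ and $v=(yP_2^+,yP_2^-)$. We take $q$ so large
that $H(v)>H_1$. The pairing at $v$ has matrix $\diag(1,N^2)$. Consider
$a_0=(N,1)\in L^+$ and $b_0=(N,-1)\in L^-$. They pair to $0$, and all
pairings involving either of them are multiples of $N=\Delta_1^{m_1/2}$. So
the edge $a_0b_0$ is a whole component of $\Phi_v$. Our square is an edge of
$\Phi_v$ with $\Delta_2=1$. So it lies in a different component, which we
call~$\mathcal C$.

Next we find an element $\gamma\in\Gamma$ that fixes $v$ and acts on its
plane as a nontrivial transvection fixing $a_0$. Let $e$ be the conjugate of
the Chevalley generator $e_2$ by an element of $\varphi_2(\SL_2(\Z))$ sending
$w_2$ to $a_0$. The divided powers of $e$ preserve $M_\Z$. Choose $r$ with
$(\ad e_1)^{r+1}e=0$. Then
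$$
y\,\frac{e^n}{n!}\,y^{-1}
=\sum_{j\leq rn}q^{-2j}\,\frac{(\ad e_1)^j}{j!}\Bigl(\frac{e^n}{n!}\Bigr)
$$
sends $M_\Z$ into $q^{-2rn}M_\Z$. So $\gamma=y\exp(q^{2r}e)\,y^{-1}$ and its
inverse preserve $M_\Z$. Since $y$ fixes $Y$ pointwise, $\gamma$ is as
required.

We claim that $\gamma\mathcal C\neq\mathcal C$. The only vertices of the link
that $\gamma$ fixes are $a_0$ and $b_0$, and it preserves the bipartition. So
if it preserved the tree $\mathcal C$, it would translate along an axis in
$\mathcal C$. The seminorm $|\det(a_0,\,\cdot\,)|$ is $\gamma$-invariant and
positive on $\mathcal C$. It would attain a maximum on the axis, contrary to
lemma~\ref{lem-forest}\eqref{it-convex}. This proves the claim.

Let $z$ be one of the two non-even corners of our square, regarded also as a
vertex of $\mathcal C$. Follow the path $o,z,v,\gamma z,\gamma o$, and return
to $o$ by a path whose even vertices have height${}\leq H_1$. Consider the
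filling \eqref{eq-filling} of this cycle. It involves $v$, because
$z\neq\gamma z$. Let $v'$ be an even vertex of the filling of greatest
height. By lemma~\ref{lem-forest}, the squares of the filling at $v'$ form a
nonzero $1$-chain in the forest $\Phi_{v'}$. This chain has nonzero boundary,
so $v'$ lies on the cycle. As $H(v')\geq H(v)>H_1$, this forces $v'=v$. The
boundary of the chain is then $\pm(z-\gamma z)$. So $z$ and $\gamma z$ lie in
the same component of $\Phi_v$, contradicting the claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abramenko}
P. Abramenko, On finite and elementary generation of $\SL_2(R)$,
arXiv:0808.1095.

\bibitem{ACLM}
A. Ali, L. Carbone, D. Liu and S. H. Murray, Strong integrality of inversion
subgroups of Kac--Moody groups, arXiv:2210.01644.

\bibitem{Allcock}
D. Allcock, Steinberg groups as amalgams, {\it Algebra Number Theory}
{\bf 10} (2016).

\bibitem{Allcock-affine}
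D. Allcock, Presentation of affine Kac--Moody groups over rings,
{\it Algebra Number Theory} {\bf 10} (2016); arXiv:1409.0176.

\bibitem{AR}
A. Ash and L. Rudolph, The modular symbol and continued fractions in higher
dimensions, {\it Invent. Math.} {\bf 55} (1979) 241--250.

\bibitem{BM}
S. Bachmuth and H. Y. Mochizuki, $E_2\neq SL_2$ for most Laurent polynomial
rings, {\it Amer. J. Math.} {\bf 104} (1982) 1181--1189.

\bibitem{BMS}
H. Bass, J. Milnor and J.-P. Serre, Solution of the congruence subgroup
problem for $\SL_n$ ($n\geq3$) and $\mathrm{Sp}_{2n}$ ($n\geq2$),
{\it Publ. Math. IH\'ES} {\bf 33} (1967) 59--137.

\bibitem{BB}
M. Bestvina and N. Brady, Morse theory and finiteness properties of groups,
{\it Invent. Math.} {\bf 129} (1997) 445--470.

\bibitem{BW}
K.-U. Bux and K. Wortman, A geometric proof that $\SL_2(\Z[t,t^{-1}])$ is not
finitely presented, {\it Algebr. Geom. Topol.} {\bf 6} (2006) 839--852.

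\bibitem{Chu}
H. Chu, On the $GE_2$ of graded rings, {\it J. Algebra} {\bf 90} (1984)
208--216.

\bibitem{Cohn}
P. M. Cohn, On the structure of the $\GL_2$ of a ring,
{\it Publ. Math. IH\'ES} {\bf 30} (1966) 5--53.

\bibitem{FZ}
S. Fomin and A. Zelevinsky, Double Bruhat cells and total positivity,
{\it J. Amer. Math. Soc.} {\bf 12} (1999) 335--380.

\bibitem{Hutchinson}
K. Hutchinson, $GE_2$ rings and a graph of unimodular rows,
{\it J. Pure Appl. Algebra} {\bf 226} (2022).

\bibitem{IS}
V. Ionin and A. Semidetnov, An explicit non-elementary matrix over a
bivariate Laurent polynomial ring, arXiv:2609.04275.

\bibitem{Liehl}
B. Liehl, On the group $\SL_2$ over orders of arithmetic type,
{\it J. Reine Angew. Math.} {\bf 323} (1981) 153--171.

\bibitem{Marquis}
T. Marquis, {\it An introduction to Kac--Moody groups over fields}, European
Mathematical Society, 2018.

\bibitem{MM}
T. Marquis and B. M\"uhlherr, Presentation and uniqueness of Kac--Moody
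groups over local rings, arXiv:2510.11272.

\bibitem{Milnor}
J. Milnor, {\it Introduction to algebraic $K$-theory}, Princeton University
Press, 1971.

\bibitem{SW}
G. Segal and G. Wilson, Loop groups and equations of KdV type,
{\it Publ. Math. IH\'ES} {\bf 61} (1985) 5--65.

\bibitem{Serre}
J.-P. Serre, {\it Trees}, Springer, 1980.

\bibitem{Suslin}
A. A. Suslin, On the structure of the special linear group over polynomial
rings, {\it Math. USSR Izv.} {\bf 11} (1977) 221--238.

\bibitem{Tits}
J. Tits, Uniqueness and presentation of Kac--Moody groups over fields,
{\it J. Algebra} {\bf 105} (1987) 542--573.

\bibitem{Vaserstein}
L. N. Vaserstein, On the group $\SL_2$ over Dedekind rings of arithmetic
type, {\it Math. USSR Sb.} {\bf 18} (1972) 321--332.

\bibitem{Wright}
D. Wright, The amalgamated free product structure of
$\GL_2(k[X_1,\dots,X_n])$ and the weak Jacobian theorem for two variables,
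{\it J. Pure Appl. Algebra} {\bf 12} (1978) 235--251.

\end{thebibliography}

\end{document}
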